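\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\zb}{{\bar z}}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\DeclareMathOperator{\Pf}{Pf}

\begin{document}

\title[Vortex solutions of the complex sine-Gordon II equation]{Vortex solutions of the complex sine-Gordon II equation: B\"acklund transformation and classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all solutions of the complex sine-Gordon II equation in the plane whose modulus tends to one. Those of degree $n$ form one family, parametrized by $S^1\times\C^{|n|}$, and arise from the constants by $|n|$ steps of a B\"acklund transformation. They are algebraic and nondegenerate, and every pair of consecutive Adler--Moser polynomials occurs as a limiting vortex configuration. This solves a problem raised by Chen, Gui, Liu, Yang and Yang.
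\end{abstract}

\maketitle

\section{Introduction and statement of main results}

The complex sine-Gordon II equation was introduced by Getmanov \cite{Ge} as an integrable theory of a complex scalar field. In the Euclidean plane it reads
\begin{equation}\label{CSG}
\Delta\psi+\frac{\bar\psi\,\nabla\psi\cdot\nabla\psi}{2-|\psi|^2}+\frac12(1-|\psi|^2)(2-|\psi|^2)\psi=0,
\end{equation}
where the dot product is complex bilinear. It is the Euler--Lagrange equation of
\[
\int\frac{|\nabla\psi|^2}{1-|\psi|^2/2}+\frac12(1-|\psi|^2)^2,
\]
which differs from the Ginzburg--Landau energy only in the metric on the target. A \emph{solution} will mean a smooth map $\psi:\R^2\to\C$ with $|\psi|^2<2$ satisfying \eqref{CSG}. We call it a \emph{vortex solution} if $|\psi|\to1$ at infinity. Its \emph{degree} is then its winding number on large circles, and $\M_n$ denotes the set of vortex solutions of degree $n$. Complex conjugation exchanges $\M_n$ and $\M_{-n}$.

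\medskip

For the Ginzburg--Landau equation, Brezis, Merle and Rivi\`ere \cite{BMR} proved that the potential energy is quantized when it is finite. Mironescu \cite{Mi} proved that such solutions of degree one are equivariant, that is, of the form $F(r)e^{i\theta}$ up to translation and phase. Whether $|\psi|\to1$ forces finite potential energy, and what the solutions of higher degree are, were asked by Brezis \cite{Br}. Equation \eqref{CSG} is an integrable model in which the same questions can be posed.

\medskip

Put $z=(x_1+ix_2)/2$ and $\rho=|z|^2$. The simplest nonconstant vortex solution is
\[
\psi_1=\frac{z}{\sqrt{1+\rho}}.
\]
Barashenkov and Pelinovsky \cite{BP} found equivariant solutions of higher degree by a recursion for a Painlev\'e equation; see also \cite{OB}. Recently Chen, Gui, Liu, Yang and Yang \cite{CGLYY} discovered that the symmetry can break. They found a kernel in the Fourier modes $\pm3$ at the equivariant solution of degree two, and obtained an explicit non-equivariant family by undetermined coefficients. They predicted that the solutions of degree $n$ are associated with polynomials of degree $2n^2$, with vortices determined by two consecutive Adler--Moser polynomials. They left the general construction and the classification open.

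Our main result settles this problem.

\begin{theorem}\label{main}
A solution of \eqref{CSG} is a vortex solution if and only if $1-|\psi|^2\in L^2(\R^2)$. For every $n\ge0$, the recursion \eqref{rec} below defines a bijection
\[
S^1\times\C^n\to\M_n,\qquad (a,c)\mapsto\psi_{a,c},
\]
and $\psi_{a,c}(x)$ is smooth in $(a,c,x)$. Every $\psi\in\M_n$ satisfies
\[
\int_{\R^2}(1-|\psi|^2)^2\,dx=4\pi n^2,\qquad \psi=\frac{G}{\sqrt D},
\]
where $G$ and $D>0$ are polynomials in $x_1,x_2$ of degrees $n^2$ and $2n^2$.
\end{theorem}

\begin{corollary}\label{low}
Up to translation and a constant phase, $\psi_1$ is the only vortex solution of degree one, and those of degree two are
\[
\psi_{2,\alpha}=\frac{z^2(\rho+6)+\alpha\zb}{\sqrt{|z^2(\rho+6)+\alpha\zb|^2+|2z^3-\alpha|^2+36(\rho+2)^2}},\qquad\alpha\in\C .
\]
\end{corollary}

In particular, the family of \cite{CGLYY} is contained in this list. To describe the vortices in general, recall that the Adler--Moser polynomials \cite{AM} are defined by $\theta_{-1}=\theta_0=1$ and
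\[
\theta_{j+1}'\theta_{j-1}-\theta_{j+1}\theta_{j-1}'=(2j+1)\theta_j^2,\qquad j\ge0,
\]
with one free constant at each step.

\begin{theorem}\label{AMthm}
For every such sequence and every $n\ge1$ there are $\psi_\varepsilon=G_\varepsilon/\sqrt{D_\varepsilon}\in\M_n$ such that, coefficientwise as $\varepsilon\to0$,
\[
G_\varepsilon(z/\varepsilon)\to\theta_n\bar\theta_{n-1},\qquad D_\varepsilon(z/\varepsilon)\to|\theta_n\theta_{n-1}|^2 .
\]
\end{theorem}

Thus the vortices of $\psi_\varepsilon(z/\varepsilon)$ concentrate at the roots of $\theta_n$, with positive sign, and of $\theta_{n-1}$, with negative sign. Our last result says that the linearized equation has no bounded solutions besides those coming from the parameters.

\begin{theorem}\label{nondeg}
For every $(a,c)\in S^1\times\C^n$, the bounded solutions of the linearization of \eqref{CSG} at $\psi_{a,c}$ form a real vector space of dimension $2n+1$. It is spanned by the derivatives of $\psi_{a,c}$ with respect to $\arg a$, $\operatorname{Re}c_j$ and $\operatorname{Im}c_j$.
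\end{theorem}

The strategy comes from the work of Liu, Wei and Yang \cite{LWY} on lumps of the KP-I equation. They link solutions of high energy to solutions of low energy by B\"acklund transformations, gaining free complex parameters along the way. They then carry the kernel of the linearized operator along the chain, following Liu and Wei \cite{LW}.

To use this idea we need a suitable transformation for \eqref{CSG}, and we have not found ours in the literature. The recursions of \cite{BP,OB} act on equivariant solutions, and the non-coaxial vortices of \cite{BSD} solve the other complex sine-Gordon equation. The main point is that our transformation never creates a singularity, thanks to a pointwise gradient estimate valid for all solutions. It can therefore be run downwards from an unknown solution, and this gives the classification.

Several classical tools enter the proofs: the spinor representation of surfaces and its behavior under inversion \cite{Ko,Ta}, Ahlfors' form of the Schwarz lemma \cite{Ah}, a Pohozaev argument as in \cite{BMR}, and the Pfaffian form of the Moutard transformation \cite{AN}.

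\medskip

Section 2 introduces the transformation, computes its first two steps, and proves Theorems \ref{main} and \ref{AMthm}. In Section 3 we linearize it and prove Theorem \ref{nondeg}.

\section{B\"acklund transformation from low degree solutions to high degree ones}

From now on, derivatives and integrals refer to the $z$-plane, whose area element is $dx/4$, and $r=|z|$. We work with $\chi=\psi/\sqrt2$, which we also call a solution, and put
\[
N=1-|\chi|^2,\qquad u=1-2|\chi|^2,\qquad b=\bar\chi_z/N .
\]
Equation \eqref{CSG} becomes
\begin{equation}\label{eq}
\chi_{z\zb}+\frac{\bar\chi\chi_z\chi_\zb}{N}+uN\chi=0,
\end{equation}
or equivalently
\begin{equation}\label{sys}
\chi_\zb=N\bar b,\qquad b_\zb=(|b|^2-u)\bar\chi .
\end{equation}
The transformation will preserve the two functions
\[
V=u-2|b|^2,\qquad W=1-V=2|\chi|^2+2|b|^2 .
\]

By \eqref{sys}, $(\chi b)_\zb=|b|^2-u|\chi|^2$ is real. Hence there is a function $w>0$, unique up to a constant factor, with
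\begin{equation}\label{w}
(\log w)_z=-\chi b,\qquad\text{and then}\qquad V=u^2+2(\log w)_{z\zb}.
\end{equation}
Objects attached to the conjugate solution $\bar\chi$ will carry a star. One may take $w_*=N/w$, so that
\begin{equation}\label{star}
V+V_*=2u^2+2(\log N)_{z\zb},\qquad V-V_*=\frac{2(|\chi_z|^2-|\chi_\zb|^2)}{N^2}.
\end{equation}

The functions $p=wb$ and $q=w\bar\chi$ solve the Dirac system
\begin{equation}\label{dirac}
p_\zb=-uq,\qquad q_z=up .
\end{equation}
Thus $(p^2)_\zb=-(q^2)_z$, and there is a function $m$, unique up to an additive constant, with
\begin{equation}\label{m}
m_z=2p^2,\qquad m_\zb=-2q^2 .
\end{equation}
In terms of $t=m/w^2$ this reads
\begin{equation}\label{t}
t_z=2b(t\chi+b),\qquad t_\zb=2\bar\chi(t\bar b-\bar\chi).
\end{equation}
So \eqref{t} has exactly one solution for each value of $t(0)\in\C$, and two solutions differ by a multiple of $w^{-2}$. For any solution $t$ we define
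\begin{equation}\label{BT}
\B(\chi,t)=\frac{t\chi+b}{\sqrt{1+|t|^2}},
\end{equation}
and call it a \emph{partner} of $\chi$. The next lemma is the computation behind this definition.

\begin{lemma}\label{triple}
The triples
\[
(f,g,h)=\Big(\frac\chi w,\frac{\bar b}w,\frac1{w^2}\Big),\qquad
(\hat f,\hat g,\hat h)=(mf+p,\ mg-q,\ |m|^2h+w^2)
\]
both satisfy
\begin{equation}\label{fgh}
f_\zb=g,\qquad g_z=-Vf,\qquad h_z=2f\bar g,\qquad (1-V)h=2|f|^2+2|g|^2 .
\end{equation}
Conversely, if a triple satisfies \eqref{fgh} and $|f|^2<h$, then $\chi=f/\sqrt h$ is a solution, with $b=\bar g/\sqrt h$, $w=h^{-1/2}$ and the given $V$.
\end{lemma}

\begin{proof}
For the first triple, \eqref{fgh} follows from \eqref{sys} and \eqref{w}. For the second we use \eqref{dirac}, \eqref{m} and
\[
qf=|\chi|^2,\quad pg=|b|^2,\quad hp^2=p\bar g,\quad h\bar q^2=f\bar q,\quad (w^2)_z=-2p\bar q .
\]
They give
\begin{align*}
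\hat f_\zb&=mg-(2|\chi|^2+u)q=\hat g,\\
\hat g_z&=-Vmf+(2|b|^2-u)p=-V\hat f,\\
\hat h_z&=2|m|^2f\bar g+2\bar mp\bar g-2mf\bar q-2p\bar q=2\hat f\,\overline{\hat g}.
\end{align*}
The last equation in \eqref{fgh} follows from
\begin{equation}\label{hats}
\hat f=w(t\chi+b),\qquad\hat g=w(t\bar b-\bar\chi),\qquad\hat h=w^2(1+|t|^2).
\end{equation}
For the converse, that equation says $V=u-2|b|^2$. The other three give $(\log w)_z=-\chi b$, $\chi_\zb=N\bar b$ and $\bar b_z=-(V+|b|^2)\chi=(|b|^2-u)\chi$.
\end{proof}

To apply the converse to the second triple we need $|\hat f|^2<\hat h$. This will follow from an estimate which requires no assumption at infinity.

\begin{lemma}\label{grad}
Let $\chi$ be any solution and $Y=2(\chi b_z-b\chi_z)$. Then
\begin{equation}\label{WY}
Y_\zb=W_z,\qquad\text{and}\qquad(\log W)_{z\zb}=\frac{|Y|^2}{W^2}+W-1\quad\text{where }W>0 .
\end{equation}
Moreover $W\le1$. Consequently $V,V_*\ge0$, $|\chi|^2\le\frac12$, and
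\begin{equation}\label{modica}
2|\chi_z|^2\le uN^2,\qquad 2|\chi_\zb|^2\le uN^2 .
\end{equation}
\end{lemma}

\begin{proof}
From the definitions, $W=2(\hat fg-f\hat g)$ and $Y=2(\hat f_zf-\hat ff_z)$. By \eqref{fgh}, both $Y_\zb$ and $W_z$ equal $2(\hat f_zg-f_z\hat g)$.

Next let $e=|p|^2+|q|^2=w^2W/2$. By \eqref{dirac},
\[
e_z=p_z\bar p+\bar q_zq,\qquad e_{z\zb}=|p_z|^2+|\bar q_z|^2-u^2e .
\]
Since $p_z\bar q-p\bar q_z=w^2Y/2$, Lagrange's identity gives $(\log e)_{z\zb}=|Y|^2/W^2-u^2$. Together with \eqref{w} this proves \eqref{WY}.

On the disc $|z-z_0|<R$ put $\varrho=2R^2(R^2-|z-z_0|^2)^{-2}$. Then $(\log\varrho)_{z\zb}=\varrho$ and $|(\log\varrho)_z|^2\le2\varrho$. Hence $\varrho_{z\zb}\le3\varrho^2$, and $(\log(1+3\varrho))_{z\zb}\le3\varrho$. The quotient $W/(1+3\varrho)$ tends to zero at the boundary. At a positive maximum, \eqref{WY} gives $W-1\le3\varrho$. So the quotient is at most $1$ throughout the disc, and $W(z_0)\le1+6R^{-2}$. Let $R\to\infty$, and apply the result also to $\bar\chi$.
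\end{proof}

By Lemma \ref{grad} and interior elliptic estimates, all derivatives of any solution are bounded.

\begin{proposition}\label{back}
Every partner $\hat\chi=\B(\chi,t)$ is a solution, and
\begin{equation}\label{rel}
\hat V=V,\qquad \hat w^{-2}=w^2(1+|t|^2),\qquad \hat u^2-u^2=\big(\log(|m|^2+w^4)\big)_{z\zb}.
\end{equation}
The function $\hat t=-\bar t$ solves \eqref{t} for $\hat\chi$, and
\begin{equation}\label{inv}
\B(\hat\chi,\hat t)=-\chi .
\end{equation}
If $\chi\not\equiv0$, different solutions $t$ give different partners.
\end{proposition}

\begin{proof}
By \eqref{hats}, $\hat\chi=\hat f/\hat h^{1/2}$, and $|\hat\chi|^2\le W/2\le\frac12$ by \eqref{fgh} and Lemma \ref{grad}. So Lemma \ref{triple} applies. It gives the first two formulas in \eqref{rel}, and the third follows from \eqref{w}. It also gives
\begin{equation}\label{su2}
\begin{pmatrix}\hat\chi\\ \hat b\end{pmatrix}=\frac1{\sqrt{1+|t|^2}}\begin{pmatrix}t&1\\-1&\bar t\end{pmatrix}\begin{pmatrix}\chi\\ b\end{pmatrix}.
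\end{equation}
Therefore
\[
\hat t\hat\chi+\hat b=-\sqrt{1+|t|^2}\,\chi,\qquad \hat t\,\overline{\hat b}-\overline{\hat\chi}=-\sqrt{1+|t|^2}\,\bar b .
\]
The first identity is \eqref{inv}. The right sides of \eqref{t} for $(\hat\chi,\hat t)$ are now $-2\chi(\bar tb-\chi)$ and $-2\bar b(\bar t\bar\chi+\bar b)$. By \eqref{t} for $(\chi,t)$, these equal $\hat t_z$ and $\hat t_\zb$.

Finally, an element of $SU(2)$ is determined by its value on one nonzero vector. So \eqref{su2} determines $t$ at any point where $\chi\ne0$, and hence everywhere.
\end{proof}

Geometrically, \eqref{dirac} and \eqref{m} are the spinor representation of a surface $(m,w^2)$ in the upper half space, and $\B$ inverts this surface about a boundary point.

We can now define the family of Theorem \ref{main}. For $(a,c)\in S^1\times\C^n$ let
\begin{equation}\label{rec}
\chi_0=\frac a{\sqrt2},\qquad \chi_j=-\overline{\B(\chi_{j-1},t_j)},\quad t_j(0)=c_j,\qquad\psi_{a,c}=\sqrt2\,\chi_n,
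\end{equation}
where $t_j$ solves \eqref{t} for $\chi_{j-1}$. Each step consists of two quadratures, so the dependence on $(a,c)$ is smooth.

\subsection{The solutions of degree one and two}

Take $\chi_0=1/\sqrt2$. Then $b=0$, $t=c_1-\zb$, and $\sqrt2\chi_1=\psi_1(z-\bar c_1)$. For $\chi_1=\psi_1/\sqrt2$ we find
\[
w=\frac{\rho+2}{\sqrt{2(1+\rho)}},\qquad p=-\frac{\zb^2}{2(1+\rho)},\qquad q=\frac{\zb(\rho+2)}{2(1+\rho)} .
\]
The solutions of \eqref{m} are
\[
m=-\frac16\Big(\frac{\zb^3(\rho+4)}{1+\rho}+\bar\alpha\Big),\qquad\alpha\in\C .
\]
Hence
\[
\hat f=-\frac{\zb^2(\rho+6)+\bar\alpha z}{6(\rho+2)},\qquad\hat h=\frac{D}{18(\rho+2)^2},
\]
where
\[
D=\rho^4+16\rho^3+72\rho^2+144\rho+144+2(\rho+4)\operatorname{Re}(\bar\alpha z^3)+|\alpha|^2(1+\rho).
\]
This is the expression under the square root in Corollary \ref{low}, so $\sqrt2\chi_2=\psi_{2,\alpha}$. The transformation commutes with translations, and $\B(a\chi,\bar a^2t)=\bar a\B(\chi,t)$ for $|a|=1$. Corollary \ref{low} will therefore follow from Theorem \ref{main}.

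\subsection{The general case}

To see how the transformation changes the degree, we first study an arbitrary vortex solution at infinity.

\begin{lemma}\label{finite}
For a solution $\chi$, $u\to0$ at infinity if and only if $u\in L^2$. In this case $V,V_*\in L^1$.
\end{lemma}

\begin{proof}
Since $u$ is Lipschitz, $u\in L^2$ implies $u\to0$. Assume conversely that $u\to0$. By \eqref{modica} and interpolation, all derivatives of $\chi$ tend to zero, and so do $V$ and $Y$. On $r>R_0$, with $R_0$ large, the function $\sigma=-\log W\ge0$ is small and \eqref{WY} reads
\begin{equation}\label{sigma}
-\sigma_{z\zb}+1-e^{-\sigma}=e^{2\sigma}|Y|^2,\qquad Y_\zb=-e^{-\sigma}\sigma_z .
\end{equation}

Let $\eta$ be a cutoff with compact support in $r>R_0$, and let $\kappa\in\C$. Differentiating the first equation and testing with $\eta^2\nabla\sigma$ gives
\[
\int\eta^2|\nabla\sigma|^2\le C\int|\nabla\eta|^2|\nabla\sigma|^2+C\sup_{r>R_0}|Y|\int\eta^2(|\nabla Y|^2+|\nabla\sigma|^2).
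\]
The second equation and the identity $\|\nabla F\|_2=2\|F_\zb\|_2$ for $F=\eta(Y-\kappa)$ give
\[
\int\eta^2|\nabla Y|^2\le C\int\eta^2|\nabla\sigma|^2+C\int|\nabla\eta|^2|Y-\kappa|^2 .
\]
For $R_0$ large we obtain
\[
\int\eta^2(|\nabla Y|^2+|\nabla\sigma|^2)\le C\int|\nabla\eta|^2(|Y-\kappa|^2+|\nabla\sigma|^2).
\]
Let $\eta$ rise from $0$ to $1$ on the annulus $R<r<2R$, and let $\kappa$ be the mean of $Y$ there. Near infinity we use logarithmic cutoffs, whose contribution tends to zero because $Y$ and $\nabla\sigma$ are bounded. It follows that $I(R)=\int_{r>R}(|\nabla Y|^2+|\nabla\sigma|^2)$ is finite, and Poincar\'e's inequality gives $I(2R)\le C(I(R)-I(2R))$. Thus $I(R)=O(R^{-\delta})$ for some $\delta>0$. By H\"older's inequality on dyadic annuli, $\nabla Y\in L^s$ for some $s\in(1,2)$. By Sobolev's inequality, and since $Y$ is bounded and tends to zero, $Y\in L^{2^k}$ for some $k\ge1$.

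We now lower $k$. By \eqref{sigma}, $-\sigma_{z\zb}+\sigma/2\le C|Y|^2$ on $r>R_0$. After cutting off $\sigma$ and applying the maximum principle, we get
\[
0\le V\le\sigma\le C\,K*(|Y|^2+\mathbf 1_{r<2R_0})\quad\text{on }r>2R_0,
\]
where $K\in L^1$ is the fundamental solution of $\frac12-\partial_z\partial_\zb$. So $V\in L^{2^{k-1}}$. Suppose $k\ge2$, and let $S$ be the Beurling transform. As $Y_\zb=-V_z$, the function $Y+SV$ is entire. It lies in $L^{2^k}+L^{2^{k-1}}$, so it vanishes, and $Y\in L^{2^{k-1}}$. Repeating this we reach $V\in L^1$. The same holds for $V_*$.

Finally, test the first identity in \eqref{star} with $\eta_0(z/R)$, for a fixed cutoff $\eta_0$ equal to $1$ near the origin. Since $\log N\to\log\frac12$, letting $R\to\infty$ gives
\begin{equation}\label{sum}
2\int u^2=\int(V+V_*)<\infty.\qedhere
\end{equation}
\end{proof}

\begin{lemma}\label{asym}
A vortex solution of degree $n$ satisfies
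\[
w=r^{\,n+o(1)}\ \text{ as }r\to\infty,\qquad\int u^2=\pi n^2,\qquad\int V=\pi n(n+1).
\]
In particular, it is constant if $n=0$.
\end{lemma}

\begin{proof}
The Jacobian $J=|\chi_z|^2-|\chi_\zb|^2$ is integrable by \eqref{star}, and it vanishes where $|\chi|^2=\frac12$ by \eqref{modica}. The degree formula and dominated convergence give
\[
\int\frac J{N^2}=n\int_{|\zeta|^2<1/2}\frac{1}{(1-|\zeta|^2)^2}=\pi n .
\]
With \eqref{star} and \eqref{sum} this yields $\int V=\int u^2+\pi n$.

Hence $F=\Delta\log w=2(V-u^2)$ lies in $L^1\cap L^\infty$ and has integral $2\pi n$. Its potential
\[
\frac1{2\pi}\int\log\frac{|z-\zeta|}{1+|\zeta|}\,F(\zeta)
\]
is $(n+o(1))\log r$, by dominated convergence, and its gradient tends to zero. The gradient of $\log w$ also tends to zero, so the two functions differ by a constant. This proves the first assertion.

Write $\log w=n\log r+v$ and $\log w_*=-n\log r+v_*$. Both $v$ and $v_*$ are $o(\log r)$ and have integrable Laplacian on $r>1$. Let $\eta=\eta_1(\log r/\log R)$, where $0\le\eta_1\in C_c^\infty(\frac12,3)$ equals $1$ on $[1,2]$. Then
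\begin{equation}\label{cacc}
\int_{R<r<R^2}|\nabla v|^2\le\frac12\int v^2\Delta\eta-\int\eta\,v\Delta v=o(\log R),
\end{equation}
and likewise for $v_*$.

By \eqref{sys}, the function $\Theta=b\chi_z$ satisfies $\Theta_\zb=uN_z=\frac14(u^2)_z$. For large $r$,
\[
\Theta=\frac N{|\chi|^2}(\log w)_z(\log w_*)_z .
\]
By \eqref{cacc}, $\Theta$ differs from $-n^2/(4z^2)$ by a function whose $L^1$ norm on $R<r<R^2$ is $o(\log R)$. Now let $\eta=\eta_2(\log r/\log R)$, where $\eta_2=1$ on $(-\infty,1]$ and $\eta_2=0$ on $[2,\infty)$. Integration by parts gives
\[
\frac14\int u^2(z\eta)_z=\int\Theta\,(z\eta)_\zb=\int\Theta\,\frac z\zb\,\frac{\eta_2'}{2\log R}=\frac{\pi n^2}4+o(1).
\]
Letting $R\to\infty$ gives $\int u^2=\pi n^2$. If $n=0$, then $u\equiv0$, and $\chi$ is constant by \eqref{modica}.
\end{proof}

The key result of this section describes all partners of a vortex solution.

\begin{proposition}\label{ladder}
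Let $\chi$ be a vortex solution of degree $n$. All its partners are vortex solutions. If $n\ge0$, they all have degree $-n-1$. If $n\le-1$, exactly one of them has degree $-n-1$, and the others have degree $n$.
\end{proposition}

\begin{proof}
By \eqref{m} and Lemma \ref{asym},
\begin{equation}\label{dm}
|\nabla m|\le Cw^2\le r^{2n+o(1)} .
\end{equation}
So $\Phi=\log(|m|^2+w^4)$ is at most $C\log r$ for large $r$. By \eqref{rel}, its mean $\Phi_R$ over the circle $r=R$ satisfies
\[
R\frac{d\Phi_R}{dR}=\frac2\pi\int_{r<R}(\hat u^2-u^2).
\]
If $\hat u\notin L^2$, then $\Phi_R/\log R\to+\infty$, which is impossible. Hence $\hat\chi$ is a vortex solution, of some degree $\hat n$. Since $\hat V=V$, Lemma \ref{asym} gives $\hat n(\hat n+1)=n(n+1)$, so $\hat n\in\{n,-n-1\}$. It also gives
\begin{equation}\label{growth}
|m|^2+w^4=w^2/\hat w^2=r^{2(n-\hat n)+o(1)} .
\end{equation}

If $n\ge1$, the left side of \eqref{growth} is at least $r^{4n+o(1)}$, so $\hat n\ne n$. If $n=0$, then $\chi$ and $w$ are constant and $m=\text{const}-2q^2\zb$ with $q\neq0$, so $\hat n=-1$.

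If $n\le-1$, then by \eqref{dm} $m$ has a limit $m_\infty$ at infinity, and $|m-m_\infty|\le r^{2n+1+o(1)}$. Now \eqref{growth} shows that $\hat n=n$ if $m_\infty\ne0$, and $\hat n\ne n$ if $m_\infty=0$. The latter happens for exactly one choice of the additive constant in $m$.
\end{proof}

It remains to explain why the quadratures in \eqref{rec} produce polynomials. Call a function \emph{tempered} if it and all its derivatives have at most polynomial growth.

\begin{proposition}\label{poly}
If $\chi$ is a vortex solution of degree $n\ge0$, then $\chi=G/\sqrt{2D}$, where $G$ and $D>0$ are polynomials of degrees $n^2$ and $2n^2$. Moreover, $D$ and $w$ are comparable to $(1+r)^{2n^2}$ and $(1+r)^n$.
\end{proposition}

\begin{proof}
By Proposition \ref{ladder} there are vortex solutions $\chi_n=\chi,\chi_{n-1},\dots,\chi_0$ such that $\chi_{j-1}$ has degree $j-1$ and is a partner of $\bar\chi_j$. Thus $V_{j-1}=(V_j)_*$ and $V_0=0$. For each of them put
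\[
M=h-|f|^2=N/w^2=w_*/w .
\]
The functions $f$ and $M^{\pm1}$ are tempered. By \eqref{fgh} and \eqref{w},
\begin{equation}\label{M}
M_z=\bar f_zf-\bar ff_z,\qquad V_*=V+2(\log M)_{z\zb}.
\end{equation}

An \emph{array} for $V$ consists of a column $\phi$ of tempered solutions of $\phi_{z\zb}+V\phi=0$ and a skew-symmetric matrix $\Omega$ with
\[
\Omega_z=\phi_z\phi^T-\phi\phi_z^T,\qquad\Omega_\zb=\phi\phi_\zb^T-\phi_\zb\phi^T .
\]
These two equations are compatible, so any array can be enlarged by further tempered solutions. The \emph{Pfaffians} of an array are those of the principal submatrices of even order of
\[
\begin{pmatrix}\Omega&\phi\\-\phi^T&0\end{pmatrix},
\]
including the empty Pfaffian $1$. Let $T_j=(M_1\cdots M_j)^{-1}$. We claim that \emph{$T_j$ times any Pfaffian of any array for $V_j$ is a polynomial}. For $j=0$ this holds because tempered harmonic functions are polynomials.

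Let $j\ge1$, and drop the index $j$. Enlarge a given array by putting $\phi_1=\bar f$ and $\phi_2=f$ in front. By \eqref{M} we may take $\Omega_{12}=M$. With $A$ the leading $2\times2$ block, write
\[
\Omega=\begin{pmatrix}A&B\\-B^T&C\end{pmatrix},\quad
E=\begin{pmatrix}A^{-1}&0\\B^TA^{-1}&I\end{pmatrix},\quad
P=\begin{pmatrix}A^{-1}&0\\0&0\end{pmatrix},
\]
and define the Moutard transform
\[
\tilde\phi=E\phi,\qquad\tilde\Omega=\begin{pmatrix}A^{-1}&A^{-1}B\\B^TA^{-1}&C+B^TA^{-1}B\end{pmatrix}.
\]
Then $d\tilde\Omega=E\,d\Omega\,E^T$ and $dE=-E\,d\Omega\,P$. Moreover, with $\ell=\log M$,
\[
\phi^TP\phi=0,\quad\phi_z^TP\phi=-\ell_z,\quad\phi_\zb^TP\phi=\ell_\zb,\quad\phi_\zb^TP\phi_z=M_{z\zb}/M .
\]
It follows that
\[
\tilde\phi_z=E\phi_z-\ell_z\tilde\phi,\qquad\tilde\phi_\zb=E\phi_\zb-\ell_\zb\tilde\phi,\qquad
(E\phi_z)_\zb=\ell_zE\phi_\zb-\Big(V+\frac{M_{z\zb}}M\Big)\tilde\phi .
\]
Hence $\tilde\phi_{z\zb}+(V+2\ell_{z\zb})\tilde\phi=0$, and $(\tilde\phi,\tilde\Omega)$ is an array for $V_{j-1}$.

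The Schur complement of the block $A^{-1}$ in its bordered matrix is the bordered matrix of the original array. Therefore each Pfaffian of the original array, multiplied by $\Pf(A^{-1})=-1/M$, is a Pfaffian of the new one. Since $T_j=T_{j-1}/M$, the claim follows by induction.

In particular $T_n$ and $G=T_nf$ are polynomials. For $n\ge1$ so is
\begin{equation}\label{D}
D=\frac{T_n^2}{2w^2}=\frac{T_nT_{n-1}+|G|^2}2,
\end{equation}
and $\chi=G/\sqrt{2D}$. The case $n=0$ is trivial. By Lemma \ref{asym}, $T_n=r^{n(n+1)+o(1)}$ and $D=r^{2n^2+o(1)}$, uniformly in the direction. So $T_n$ and $D$ have degrees $n(n+1)$ and $2n^2$, and their leading homogeneous parts vanish on no ray. The remaining assertions follow, because $|G|^2/D\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In view of Lemmas \ref{finite} and \ref{asym} and Proposition \ref{poly}, only the bijectivity is left. The set $\M_0$ consists of the constants of modulus one. So it suffices to show that, for $n\ge0$, the map
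\[
(\chi,t(0))\mapsto\B(\chi,t)
\]
is a bijection from $\M_n\times\C$ onto $\M_{-n-1}$. It takes values in $\M_{-n-1}$ by Proposition \ref{ladder}.

Let $\hat\chi$ have degree $-n-1$. It has exactly one partner of degree $n$, say $\B(\hat\chi,\hat t)=-\chi$. Since $\B$ is odd in its first argument, \eqref{inv} gives $\hat\chi=\B(\chi,t)$ with $t=-\overline{\hat t}$. This proves surjectivity.

If also $\hat\chi=\B(\chi',t')$ with $\chi'$ of degree $n$, then $-\chi'$ is a partner of $\hat\chi$ by \eqref{inv}. Hence $\chi'=\chi$, and $t'=t$ by Proposition \ref{back}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{AMthm}]
Let $Z$ be the set of roots of $\theta_1\cdots\theta_n$, and put $F_j=\theta_j/\theta_{j-1}$. All limits below are taken in $C^\infty_{\rm loc}(\C\setminus Z)$. We choose the constants in \eqref{rec} and the normalizations of the $w_j$, depending on $\varepsilon$, so that
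\begin{equation}\label{lim}
\chi_j(z/\varepsilon)\to\frac{F_j}{\sqrt2\,|F_j|},\qquad w_j(z/\varepsilon)\to|F_j|,\qquad 0\le j\le n .
\end{equation}
For $j=0$ take $a=1$ and $w_0=1$.

Assume \eqref{lim} for some $j<n$, and let $b,p,q,w,m$ belong to $\chi_j$ and be evaluated at $z/\varepsilon$. Then $b,p\to0$ and $2q^2\to\bar F_j^2$. So the function $\mu(z)=\varepsilon m(z/\varepsilon)$ satisfies $\mu_z\to0$ and $\mu_\zb\to-\bar F_j^2$. The Adler--Moser recursion says that $(F_jF_{j+1})'=(2j+1)F_j^2$. As $\C\setminus Z$ is connected, we can choose the constant in $m$ so that
\[
\mu\to-\frac{\overline{F_jF_{j+1}}}{2j+1}.
\]
Now
\[
\hat\chi=\frac{\mu\chi_j+\varepsilon w^2b}{\sqrt{|\mu|^2+\varepsilon^2w^4}},
\]
and $w_{j+1}=\hat w_*$ is a constant multiple of $\hat N\sqrt{|\mu|^2+\varepsilon^2w^4}/w$. This gives \eqref{lim} for $j+1$.

Since $T_n=\prod_{j=1}^nw_j^2/N_j$, we get $T_n(z/\varepsilon)\to2^n|\theta_n|^2$. By \eqref{D} and \eqref{lim}, the asserted limits for $D$ and $G$ hold on $\C\setminus Z$, after multiplying them by $2^{1-2n}$ and $2^{1/2-n}$ respectively. These polynomials have bounded degree, so their coefficients converge.
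\end{proof}

\section{Nondegeneracy of the vortex solutions}

Let $\chi$ be a vortex solution of degree $n\in\mathbb Z$. Denote by $\mathcal K(\chi)$ the space of bounded solutions $\xi$ of the linearization of \eqref{eq}.

For such a $\xi$, the function $\chi+\epsilon\xi$ solves \eqref{eq} modulo $\epsilon^2$. The identities \eqref{sys}--\eqref{hats} and \eqref{rel}--\eqref{su2} involve only differentiation, smooth operations and primitives of closed forms. They therefore remain valid modulo $\epsilon^2$, and we write $\delta$ for the coefficient of $\epsilon$. In particular, for each solution $t$ of \eqref{t} the linearization of \eqref{t} has solutions $\delta t$, and they form an affine line with direction $\C w^{-2}$.

\begin{lemma}\label{lin}
If $\xi\in\mathcal K(\chi)$, then $\delta b$ and $\delta\log w$ are bounded.
\end{lemma}

\begin{proof}
Elliptic estimates show that $\nabla\xi$ is bounded, and hence so is $\delta b$.

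By Proposition \ref{poly}, applied to $\chi$ or $\bar\chi$, we have $\nabla^k\chi=O(r^{-k})$ for all $k$.For large $r$, write locally $\chi=e^\zeta$. Then \eqref{eq} becomes
\[
\zeta_{z\zb}+\frac{\zeta_z\zeta_\zb}N+uN=0 .
\]
This shows that $u=O(r^{-2})$ and $\nabla u=O(r^{-3})$. Hence $\nabla\operatorname{Re}\zeta=O(r^{-3})$, while $\nabla\operatorname{Im}\zeta=O(r^{-1})$. Put $\xi=\chi(\alpha+i\beta)$ with $\alpha,\beta$ real. Linearizing and separating real and imaginary parts gives
\begin{align}
\alpha_{z\zb}-\alpha&=O(r^{-1})(|\nabla\alpha|+|\nabla\beta|)+O(r^{-2})|\alpha|,\label{al}\\
\beta_{z\zb}&=O(r^{-1})|\nabla\alpha|+O(r^{-3})|\nabla\beta|+O(r^{-4})|\alpha| .\label{be}
\end{align}

The fundamental solution of $1-\partial_z\partial_\zb$ and its gradient are integrable and decay exponentially. So \eqref{al} gives $\alpha,\nabla\alpha=O(r^{-1})$. Then $\Delta\beta=O(r^{-2})$ by \eqref{be}. Since $\beta$ is bounded, interior estimates on discs of radius $r/2$ give $\nabla\beta=O(r^{-1})$. Returning to \eqref{al} and \eqref{be}, we obtain $\alpha,\nabla\alpha=O(r^{-2})$ and $\Delta\beta=O(r^{-3})$.

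Extend $\beta$ smoothly to the plane. Up to a constant it is the logarithmic potential of $\Delta\beta$, and its boundedness forces $\int\Delta\beta=0$. Hence $\nabla\beta=O(r^{-2}\log r)$. Finally $\chi b=|\chi|^2\bar\zeta_z/N$, so by \eqref{w}
\[
|\nabla\delta\log w|\le C(|\nabla\alpha|+|\nabla\beta|+r^{-1}|\alpha|)=O(r^{-2}\log r).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{nondeg}]
At a constant solution, the linearized equations are $\alpha_{z\zb}=\alpha$ and $\beta_{z\zb}=0$ in the whole plane. So $\mathcal K(\chi_0)=i\R\chi_0$, which is the assertion for $n=0$.

Now let $\chi$ be a vortex solution of any degree $n\in\mathbb Z$, and let $\hat\chi=\B(\chi,t)$ be a partner of degree $-n-1$. By Proposition \ref{poly} and $w_*=N/w$, the function $w$ is comparable to $(1+r)^n$, also for negative $n$. By \eqref{rel}, $1+|t|^2=(w\hat w)^{-2}$ is therefore comparable to $(1+r)^2$.

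Let $\mathcal P(\chi,t)$ be the space of pairs $(\xi,\delta t)$, where $\xi\in\mathcal K(\chi)$, $\delta t$ solves the linearization of \eqref{t}, and $\delta t=O(r)$. For such a pair,
\[
\hat\xi=\frac{t\xi+\chi\,\delta t+\delta b}{\sqrt{1+|t|^2}}-\hat\chi\,\frac{\operatorname{Re}(\bar t\,\delta t)}{1+|t|^2}
\]
is bounded by Lemma \ref{lin}. So $(\hat\xi,-\overline{\delta t})\in\mathcal P(\hat\chi,\hat t)$. The same applies starting from $\hat\chi$. By \eqref{inv}, the linearized transformation is thus an isomorphism
\begin{equation}\label{iso}
\mathcal P(\chi,t)\cong\mathcal P(\hat\chi,\hat t).
\end{equation}

We next identify these spaces. Let $\xi\in\mathcal K(\chi)$. By Lemma \ref{lin} and \eqref{m}, $\nabla\delta m=O(r^{2n})$. Since
\[
\delta t=w^{-2}\delta m-2t\,\delta\log w,
\]
the condition $\delta t=O(r)$ is equivalent to $\delta m=O(r^{2n+1})$. If $n\ge0$, it holds for every choice of the additive constant in $\delta m$. If $n\le-1$, it holds for exactly one choice, the one with $\delta m\to0$ at infinity.

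Take $n\ge0$. We have shown that $(\xi,\delta t)\mapsto(\xi,\delta t(0))$ identifies $\mathcal P(\chi,t)$ with $\mathcal K(\chi)\times\C$, and that the first component identifies $\mathcal P(\hat\chi,\hat t)$ with $\mathcal K(\hat\chi)$. So \eqref{iso} says that the differential of $(\chi,t(0))\mapsto\B(\chi,t)$ is an isomorphism
\[
\mathcal K(\chi)\times\C\to\mathcal K(\hat\chi).
\]
By induction along \eqref{rec}, the differential of $(a,c)\mapsto\chi_n$ maps $\R\times\C^n$ isomorphically onto $\mathcal K(\chi_n)$.
\end{proof}

We close with a question that is not answered here, the Morse index. When the roots are simple and distinct, the solutions of Theorem \ref{AMthm} have $n^2$ widely separated vortices. Their formal interaction energy is the real part of a holomorphic function of the positions, so its Hessian has equally many positive and negative directions. With $2n$ null directions, this suggests that the Morse index is $n(n-1)$. We have not proved this.

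\begin{thebibliography}{99}

\bibitem{AM} M. Adler and J. Moser, \emph{On a class of polynomials connected with the Korteweg--de Vries equation}, Comm. Math. Phys. 61 (1978).

\bibitem{Ah} L. V. Ahlfors, \emph{An extension of Schwarz's lemma}, Trans. Amer. Math. Soc. 43 (1938).

\bibitem{AN} C. Athorne and J. J. C. Nimmo, \emph{On the Moutard transformation for integrable partial differential equations}, Inverse Problems 7 (1991).

\bibitem{BP} I. V. Barashenkov and D. E. Pelinovsky, \emph{Exact vortex solutions of the complex sine-Gordon theory on the plane}, Phys. Lett. B 436 (1998).

\bibitem{BSD} I. V. Barashenkov, V. S. Shchesnovich and R. M. Dugmore, \emph{Noncoaxial multivortices in the complex sine-Gordon theory on the plane}, Nonlinearity 15 (2002).

\bibitem{Br} H. Brezis, \emph{Some of my favorite open problems}, Rend. Lincei Mat. Appl. 34 (2023).

\bibitem{BMR} H. Brezis, F. Merle and T. Rivi\`ere, \emph{Quantization effects for $-\Delta u=u(1-|u|^2)$ in $\R^2$}, Arch. Rational Mech. Anal. 126 (1994).

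\bibitem{CGLYY} S. Chen, C. Gui, Y. Liu, J. Yang and W. Yang, \emph{Symmetry breaking for the complex sine-Gordon equation}, arXiv:2606.14104 (2026).

\bibitem{Ge} B. S. Getmanov, \emph{Integrable two-dimensional Lorentz-invariant nonlinear model of a complex scalar field (complex sine-Gordon II)}, Theoret. and Math. Phys. 48 (1981).

\bibitem{Ko} B. G. Konopelchenko, \emph{Induced surfaces and their integrable dynamics}, Stud. Appl. Math. 96 (1996).

\bibitem{LW} Y. Liu and J. Wei, \emph{Nondegeneracy, Morse index and orbital stability of the KP-I lump solution}, Arch. Ration. Mech. Anal. 234 (2019).

\bibitem{LWY} Y. Liu, J. Wei and W. Yang, \emph{Lump type solutions: Backlund transformation and spectral properties}, arXiv preprint, December 2023.

\bibitem{Mi} P. Mironescu, \emph{Les minimiseurs locaux pour l'\'equation de Ginzburg--Landau sont \`a sym\'etrie radiale}, C. R. Acad. Sci. Paris S\'er. I Math. 323 (1996).

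\bibitem{OB} N. Olver and I. V. Barashenkov, \emph{Complex sine-Gordon-2: a new algorithm for multivortex solutions on the plane}, Theoret. and Math. Phys. 144 (2005).

\bibitem{Ta} I. A. Taimanov, \emph{The Moutard transformation of two-dimensional Dirac operators and M\"obius geometry}, Math. Notes 97 (2015).

\end{thebibliography}

\end{document}
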